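\documentclass[12pt]{article}

\usepackage{a4wide}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{question}[theorem]{Question}

\newcommand{\cR}{\mathcal{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\lx}{\mathsf{x}}
\newcommand{\ly}{\mathsf{y}}
\newcommand{\lz}{\mathsf{z}}

\begin{document}

\title{Partitioning 2-coloured complete hypergraphs into two monochromatic tight cycles or paths}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Gy\'arf\'as and S\'ark\"ozy asked whether every red-blue coloured complete $k$-uniform hypergraph can be partitioned into a red tight path and a blue tight path. This is known for $k\leq 3$, while for larger $k$ the best result, due to Pfenninger, leaves $o(n)$ of the $n$ vertices uncovered. We answer the question positively for every $k$ and all sufficiently large $n$. We also show that, for large $n$, a red tight cycle and a disjoint blue tight cycle cover all but at most $k-1$ vertices, and that they can be chosen to cover every vertex when $k$ divides $n$. Thus Lehel's Conjecture extends to tight cycles of every uniformity for large $n$ divisible by $k$. It is known not to extend to all large $n$.
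\end{abstract}

\section{Introduction}

Colour each edge of $K_n^{(k)}$, the complete $k$-uniform hypergraph on $n$ vertices, red or blue. Can the vertices always be shared between one red path and one blue path, or even between one red cycle and one blue cycle? For graphs both answers are positive. The statement for paths is due to Gerencs\'er and Gy\'arf\'as~\cite{GG}. The statement for cycles is Lehel's Conjecture, which was proved for large $n$ by \L uczak, R\"odl, and Szemer\'edi~\cite{LRS} and by Allen~\cite{Allen}, and for all $n$ by Bessy and Thomass\'e~\cite{BT}.

A \emph{tight path} is a sequence of distinct vertices, whose edges are the sets of $k$ consecutive vertices. A \emph{tight cycle} is defined in the same way from a cyclic sequence. As usual, some degenerate cases are allowed. A sequence of fewer than $k$ vertices is a path of either colour, the empty set is a cycle of either colour, and a single edge is a cycle of its own colour.

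\begin{question}[Gy\'arf\'as \& S\'ark\"ozy, \cite{GS}]\label{question}
Can the vertices of every 2-edge coloured $K_n^{(k)}$ be partitioned into a red tight path and a blue tight path?
\end{question}

Stein~\cite{Stein} gave a positive answer for $k=3$. Most other work has been on cycles. Bustamante, Corsten, Frankl, Pokrovskiy, and Skokan~\cite{BCFPS} proved that there is always a partition into boundedly many monochromatic tight cycles and single vertices. For $k=3$, Bustamante, H\`an, and Stein~\cite{BHS} covered all but $o(n)$ vertices with a red and a blue tight cycle, and a result of Garbe, Mycroft, Lang, Lo, and Sanhueza-Matamala, reported in~\cite{LP}, reduces the number of uncovered vertices to two for large $n$. Lo and Pfenninger~\cite{LP} proved the approximate statement for $k=4$, and Pfenninger then proved it in general.

\begin{theorem}[Pfenninger, \cite{Pf}]\label{approximate}
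For fixed $k$, every 2-edge coloured $K_n^{(k)}$ contains a red tight cycle and a disjoint blue tight cycle which cover $n-o(n)$ vertices.
\end{theorem}

We prove an exact version of Theorem~\ref{approximate}.

\begin{theorem}\label{cycles}
Let $k\geq 3$, let $n$ be sufficiently large, and let $r$ be the remainder of $n$ on division by $k$. Every 2-edge coloured $K_n^{(k)}$ contains a red tight cycle and a disjoint blue tight cycle which cover at least $n-r$ vertices. In particular, if $k$ divides $n$, then there is a vertex-partition into a red tight cycle and a blue tight cycle.
\end{theorem}

The divisibility condition cannot be dropped. For each $k\geq 3$, Lo and Pfenninger~\cite{LP} constructed arbitrarily large colourings with no partition into a red and a blue tight cycle. However, the obstruction disappears once one of the two cycles may be a path.

\begin{theorem}\label{paths}
Let $k\geq 3$ and let $n$ be sufficiently large. Every 2-edge coloured $K_n^{(k)}$ has a vertex-partition into a monochromatic tight cycle and a tight path of the other colour.
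\end{theorem}

This answers Question~\ref{question} for every $k$ and all $n\geq n_0(k)$. Our argument does not deal with smaller $n$.

The proof has some resemblance to that of Pokrovskiy's theorem that three monochromatic paths partition any 3-edge coloured complete graph~\cite{Pok}. His starting point is that a colour which fails to cover the vertices must leave a \emph{balanced hole}.

\begin{lemma}[Pokrovskiy, \cite{Pok}]\label{pokrovskiy}
Every graph has a vertex-partition into a path and two sets of equal size with no edges between them.
\end{lemma}

The hole is a balanced complete bipartite graph in the other two colours, and he partitions it into two paths. Connectivity of the first colour is used to deal with badly coloured holes. Just one rigid family of colourings escapes this argument, and it is treated by counting.

We do not apply Lemma~\ref{pokrovskiy} itself, but each of these steps has a counterpart for hypergraphs. In Section~2 a hole is a weighting of the vertices such that a given monochromatic component has no edge of negative weight. A component which fails to cover the vertices fractionally has a balanced hole, and the hole shows which component of the other colour to use with it. Two holes can give conflicting advice only in one rigid family of colourings, which we call \emph{layered}. In Section~3 we use this to find two cycles whose complement splits into balanced complete $k$-partite hypergraphs, each of which can be partitioned into a red and a blue path. Layered colourings are treated by counting.

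Several ideas are borrowed. Finding cycles through matchings in components is \L uczak's method~\cite{Lu}, and the topological idea behind Lemma~\ref{tree} is Pfenninger's~\cite{Pf}. Passing from small random samples to blow-ups follows Lang~\cite{Lang}. The final step in Section~3.1 is a form of the absorbing method of R\"odl, Ruci\'nski, and Szemer\'edi~\cite{RRS}.

\section{Components and balanced holes}

From now on $k\geq 3$ is fixed, and constants implied by $O(\cdot)$ depend only on $k$. An \emph{edge} is any set of $k$ vertices, and we write $\sigma+x$ for $\sigma\cup\{x\}$. Throughout this section, $S$ is a set of $s$ vertices whose edges are coloured red and blue.

Two edges are \emph{adjacent} if they share $k-1$ vertices. A \emph{component} is a maximal family of edges of one colour which is connected under adjacency. Let $T$ be the graph whose vertices are the components, two of them being joined if they contain adjacent edges. Joined components have different colours.

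\begin{lemma}\label{tree}
The graph $T$ is a tree.
\end{lemma}
\begin{proof}
Clearly $T$ is connected. Let $R$ and $B$ be joined in $T$. For adjacent edges $e$ and $f$, let $c(e,f)\in\mathbb{Z}_2$ be $1$ if one is in $R$ and the other is in $B$, and $0$ otherwise. Among three pairwise adjacent edges, two have the same colour and so lie in the same component. Hence $c$ sums to zero around every such triangle.

We show, by induction on $|S|\geq k$, that any $c$ with this property has the form $c(e,f)=g(e)+g(f)$. The case $|S|=k$ is trivial. Otherwise fix $v\in S$ and use induction to define $g$ on the edges avoiding $v$. Given $e=\tau+v$, set $g(e)=g(\tau+x)+c(e,\tau+x)$ for any $x\notin e$. This does not depend on $x$, since $e$, $\tau+x$, and $\tau+x'$ form a triangle. It remains to check adjacent edges $\tau+v$ and $\tau'+v$. These form a triangle with $\tau\cup\tau'$, which gives the required identity.

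The function $g$ is constant on components, and $RB$ is the only edge of $T$ across which it changes. So every edge of $T$ is a bridge.
\end{proof}

A \emph{branch} at a component $K$ is the family of all edges belonging to one connected piece of $T-K$. The two \emph{sides} of an edge of $T$ are defined similarly. Edges in different branches at $K$ are never adjacent.

For $w:S\to\mathbb{R}$ and $A\subseteq S$, write $w(A)=\sum_{x\in A}w(x)$ and $\|w\|=\sum_{x\in S}|w(x)|$. Let $N(w)$ be the family of edges $e$ with $w(e)<0$.

\begin{definition}
A \textbf{hole} of a family of edges $\cF$ is a function $w:S\to\mathbb{R}$ such that $N(w)\cap\cF=\emptyset$. It is \textbf{$\delta$-balanced} if $w(S)<\delta\|w\|$.
\end{definition}

A \emph{fractional matching} in $\cF$ gives nonnegative weights to the edges of $\cF$. The \emph{load} of a vertex is the total weight of the edges containing it. For $u:S\to[0,1]$, let $d(\cF,u)$ be the minimum of $u(S)$ minus the total load, over all fractional matchings in $\cF$ in which each $x$ has load at most $u(x)$. The following lemma plays the part of Lemma~\ref{pokrovskiy}.

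\begin{lemma}\label{coverorhole}
Suppose that $u:S\to[1-\delta,1]$ and $d(\cF,u)>0$. Then $\cF$ has a $\delta$-balanced hole which is negative on at least $d(\cF,u)$ vertices.
\end{lemma}
\begin{proof}
By linear programming duality, the largest total load equals $\sum_x u(x)y(x)$ for some $y\geq 0$ with $y(e)\geq k$ for all $e\in\cF$. Then $w=y-1$ is a hole with $w\geq -1$ and $\sum_x u(x)w(x)=-d(\cF,u)$. This gives the number of negative vertices, and also
$$w(S)<\sum_x(1-u(x))w(x)\leq\delta\|w\|.\qedhere$$
\end{proof}

\begin{lemma}\label{basic}
Let $s\geq 3k$ and $w:S\to\mathbb{R}$. The family $N(w)$ is connected under adjacency, and if it is empty then $\|w\|\leq 2w(S)$.
\end{lemma}
\begin{proof}
Any edge can be changed into a fixed edge of minimum weight, one vertex at a time, without its weight ever increasing. This proves the first part. If $N(w)$ is empty, then the set $P$ of negative vertices has size less than $k$. It can be completed to an edge in three disjoint ways, so $w(S\setminus P)\geq 3|w(P)|$. This is equivalent to the second part.
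\end{proof}

Thus, if $\delta\leq 1/2$ and $w$ is a $\delta$-balanced hole of a component $K$, then $N(w)$ is nonempty and lies in a single branch at $K$. We say that $w$ \emph{points into} that branch. In the following colourings, holes can point in two directions.

\begin{definition}\label{layereddefinition}
A 2-colouring of $K_n^{(k)}$ is \textbf{$\eta$-layered} if, possibly after exchanging the colours, there are $j\in\{0,\dots,k-1\}$ and a vertex-partition into sets $X$ and $Y$ with the following properties.
\begin{itemize}
\item $\big||X|-jn/k\big|\leq\eta n$, and $X=\emptyset$ if $j=0$.
\item At most $\eta n^k$ edges are \textbf{wrong}, where $e$ is wrong if it is blue and $|e\cap X|=j$, or it is red and $|e\cap X|=j\pm1$.
\end{itemize}
It is \textbf{visibly} $\eta$-layered if, in addition, either $j=0$ or $Y=\{y\notin\sigma:\sigma+y\text{ is red}\}$ for some $(k-1)$-set $\sigma$.
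\end{definition}

We call $|\tau\cap X|$ the \emph{type} of a set $\tau$. The case $j=0$ just says that one of the colours has at most $\eta n^k$ edges.

\begin{lemma}\label{stability}
For every $\eta>0$ there is $\delta\in(0,1/2]$ such that the following holds for large $s$. If some component $K$ has $\delta$-balanced holes $w$ and $w'$ pointing into different branches, then the colouring of $S$ is visibly $\eta$-layered.
\end{lemma}
\begin{proof}
Let $\theta$ be sufficiently small in terms of $k$ and $\eta$, and let $\delta=\theta^2/4$. Suppose that $K$ is red. We will repeatedly use that no edge of $N(w)$ is equal or adjacent to an edge of $N(w')$.

For $\lambda\in[0,1]$, the function $w_\lambda=(1-\lambda)w+\lambda w'$ is a hole of $K$. Consider the set of $\lambda$ for which $N(w_\lambda)$ meets the branch containing $N(w)$, and the set of $\lambda$ for which it meets some other branch. These sets are open in $[0,1]$, they are disjoint by Lemma~\ref{basic}, and they contain $0$ and $1$ respectively. So $N(w_\lambda)$ is empty for some $\lambda\in(0,1)$. After multiplying $w$ and $w'$ by positive constants, we may assume that $v=w+w'$ has $N(v)=\emptyset$, and that $\|w\|+\|w'\|=2s$.

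By Lemma~\ref{basic} we have $\|v\|\leq 2v(S)<4\delta s=\theta^2s$. It follows that $|w(S)|,|w'(S)|\leq 2\delta s$ and $\|w\|,\|w'\|\geq(1-2\delta)s$. Hence the positive and negative parts of $w$ and of $w'$ all have norm at least $s/3$.

\begin{claim}\label{bounded}
For every vertex $x$ we have $w(x),w'(x)\geq-8k^2$.
\end{claim}
\begin{proof}
Let $w'$ take its minimum value $-c$ at $y$, so that $c\geq1/3$. Let $\tau$ be a uniformly random $(k-1)$-subset of $S\setminus\{y\}$. The mean of $w'(\tau)$ is at most $(k-1)(2\delta s+c)/(s-1)\leq c/2$. Applying Markov's inequality to $w'(\tau)+(k-1)c$ shows that $w'(\tau)<c$ with probability at least $1/(2k)$. The mean of $\sum_{z\in\tau}|w(z)|$ is at most $2k$, so this sum exceeds $8k^2$ with probability at most $1/(4k)$. We can therefore fix $\tau$ with $\tau+y\in N(w')$ and $\sum_{z\in\tau}|w(z)|\leq 8k^2$. If $w(x)<-8k^2$, then $x\notin\tau$ and $\tau+x\in N(w)$, which is impossible. The bound for $w'$ follows by symmetry.
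\end{proof}

Let $S'=\{x:|v(x)|\leq\theta\}$, so that $|S\setminus S'|\leq\theta s$. Claim~\ref{bounded} gives $|w(x)|\leq 8k^2+|v(x)|$. So $w$ is $O(1)$ on $S'$, and its restriction to $S\setminus S'$ has norm $O(\theta s)$. In particular, the numbers of positive and of negative vertices of $w$ in $S'$ are both linear in $s$. Let $w(y_0)=-\alpha$ and $w(x_0)=\beta$ be the minimum and maximum of $w$ on $S'$, and note that $\alpha,\beta\geq1/4$. Let $S''=S'\setminus\{x_0,y_0\}$.

Call a $(k-1)$-set $\tau\subseteq S''$ \emph{high} if $w(\tau)\geq\alpha$, and \emph{low} if $w(\tau)\leq-\beta+k\theta$. Every $\tau$ is one or the other, since otherwise $\tau+y_0\in N(w)$ and $\tau+x_0\in N(w')$. Sets of positive vertices are high and sets of negative vertices are low. So there is a $(k-2)$-set $\pi$ contained in both a high set and a low set, and this forces
$$\alpha-\beta\leq w(\pi)\leq\alpha-\beta+k\theta.$$
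Partition $S''\setminus\pi$ into $X=\{x:\pi+x\text{ is high}\}$ and $Y=\{y:\pi+y\text{ is low}\}$. Then $w$ is within $k\theta$ of $\beta$ on $X$, and within $k\theta$ of $-\alpha$ on $Y$. Both sets have more than $k$ vertices, and together they miss only $O(\theta s)$ vertices of $S$.

Let $\mu_i=i\beta-(k-i)\alpha$. If $e\subseteq X\cup Y$ has type $i$, then $w(e)$ and $-w'(e)$ are within $2k^2\theta$ of $\mu_i$. The numbers $\mu_i$ increase from $-k\alpha$ to $k\beta$ in steps of $\alpha+\beta\geq1/2$. As consecutive types contain adjacent edges, there must be $j\in\{1,\dots,k-1\}$ with $|\mu_j|\leq2k^2\theta$. Within $X\cup Y$, all edges of smaller type lie in $N(w)$, and all edges of larger type lie in $N(w')$. An edge of type $j$ is adjacent to edges of both kinds, so it lies in $K$ and is red. An edge of type $j\pm1$ is adjacent to an edge of $K$ but is not in $K$, so it is blue.

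From $w(X\cup Y)=O(\theta s)$ we get $\beta|X|-\alpha|Y|=O(\theta s)$. Together with $\mu_j=O(\theta)$, this gives $|X|=js/k+O(\theta s)$. Finally, take a $(k-1)$-set $\sigma\subseteq X\cup Y$ of type $j$. The set $\{y\notin\sigma:\sigma+y\text{ is red}\}$ and its complement differ from $Y$ and $X$ in $O(\theta s)$ vertices. So they show that the colouring is visibly $\eta$-layered.
\end{proof}

Let $\cR$ be a family of red edges and $\cB$ a family of blue edges. A \emph{junction} is a triple $(\sigma,a,b)$, where $\sigma$ is a $(k-1)$-set, $\sigma+a\in\cR$, and $\sigma+b\in\cB$. Junctions will later be used to pick up uncovered vertices. The next definition compares the supply of junctions with the demand for them.

\begin{definition}
A \textbf{packing} of $S$ gives nonnegative weights to the edges of $\cR\cup\cB$ and the junctions lying in $S$, in such a way that every vertex has load at most $1$. Here an edge of weight $z$ puts load $z$ on each of its vertices, and a junction $(\sigma,a,b)$ of weight $z$ puts load $5z$ on each vertex of $\sigma$ and load $2z$ on each of $a$ and $b$. The \textbf{surplus} of $S$ with respect to $(\cR,\cB)$ is the maximum, over all packings, of
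$$\tfrac12(\text{total weight of the junctions})-\sum_{x\in S}(1-\text{load of }x).$$
\end{definition}

Adding a vertex to $S$ decreases the surplus by at most $1$. Deleting a vertex decreases it by at most $3k$, as we see by giving weight zero to everything containing that vertex. We now prove the main result of this section.

\begin{lemma}\label{surplus}
For every $\eta>0$ there is $\varepsilon>0$ such that the following holds for large $s$. If the colouring of $S$ is not visibly $\eta$-layered, then $S$ has surplus at least $\varepsilon s$ with respect to some red component $R$ and some blue component $B$.
\end{lemma}
\begin{proof}
We may assume that $\eta\leq 1/(2k)$. Take $\delta$ from Lemma~\ref{stability}, and set
$$\varepsilon_1=\frac{\delta\eta}{20(k+1)},\qquad\varepsilon=\frac{\delta\varepsilon_1}{20(k+1)}.$$
Call a family of edges \emph{$\lambda$-wide} if, for every set $W$ of at most $\lambda s$ vertices, it has an edge disjoint from $W$.

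Suppose that both sides of an edge $RB$ of $T$ are $\lambda$-wide. For any $W$ as above, there is a sequence of adjacent edges in $S\setminus W$ leading from one side to the other, and so there is a junction of $(R,B)$ avoiding $W$. Hence there are at least $\lambda s/(k+1)$ disjoint junctions. Give each of them weight $\delta/5$, and let $u(x)\in[1-\delta,1]$ be $1$ minus the resulting load of $x$. Completing the packing with a fractional matching shows that the surplus is at least
\begin{equation}\label{eq:surplus}
\frac{\delta\lambda s}{10(k+1)}-d(R\cup B,u).
\end{equation}

\textbf{Case 1:} Suppose that some component, say a red component $R$, has $d(R,u)\leq\varepsilon_1s$ for all $u:S\to[1-\delta,1]$. Then $R$ is $\eta$-wide, since otherwise its fractional matchings with loads at most $1$ would have total load at most $k\eta s\leq s/2$.

There are more than $\eta s^k$ blue edges. As long as some $(k-1)$-set lies in between $1$ and $\eta s$ of the remaining blue edges, delete those edges. Some blue edge survives. Given $W$ with $|W|\leq\eta s$, we can replace the vertices of this edge in $W$ one at a time, passing only through surviving edges. So its component is $\eta$-wide. Let $B$ be the neighbour of $R$ in $T$ in the direction of that component. Then (\ref{eq:surplus}) applies with $\lambda=\eta$, and it is at least $2\varepsilon_1s-\varepsilon_1s\geq\varepsilon s$.

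\textbf{Case 2:} Suppose that there is no such component. By Lemma~\ref{coverorhole}, each component $K$ has a $\delta$-balanced hole $w_K$ with at least $\varepsilon_1s$ negative vertices, so $N(w_K)$ is $(\varepsilon_1/2)$-wide. Let each $K$ choose the edge of $T$ leading to the branch into which $w_K$ points. A tree has more vertices than edges, so some edge $RB$ is chosen by both of its ends. Then (\ref{eq:surplus}) applies with $\lambda=\varepsilon_1/2$, and it equals $\varepsilon s-d(R\cup B,u)$.

If $d(R\cup B,u)>0$, then Lemma~\ref{coverorhole} gives a $\delta$-balanced hole $w$ of $R\cup B$. The family $N(w)$ lies on one side of $RB$, say the side of $R$. Now $w$ and $w_R$ are holes of $R$ pointing into different branches, which contradicts Lemma~\ref{stability}. So $d(R\cup B,u)=0$, as required.
\end{proof}

\section{Partitioning a 2-coloured complete hypergraph}

In this section we prove Theorems~\ref{cycles} and~\ref{paths}. Let $V$ be the vertex set of a 2-edge coloured $K_n^{(k)}$. The proof has two parts, which together clearly give both theorems.

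\begin{theorem}\label{notlayeredcase}
For every $\eta>0$ and all sufficiently large $n$, the conclusions of Theorems~\ref{cycles} and~\ref{paths} hold for every colouring which is not $\eta$-layered.
\end{theorem}

\begin{theorem}\label{layeredcase}
There is $\eta>0$ such that, for all sufficiently large $n$, the conclusions of Theorems~\ref{cycles} and~\ref{paths} hold for every $\eta$-layered colouring.
\end{theorem}

We use four standard tools. The first is the partite form of a theorem of Erd\H{o}s.

\begin{lemma}[Erd\H{o}s, \cite{Er}]\label{erdos}
For all $t$, $L$, and $\rho>0$ there is $m_0$ with the following property. If $V_1,\dots,V_t$ are sets of size at least $m_0$, then every subset of $V_1\times\dots\times V_t$ of density at least $\rho$ contains a product $U_1\times\dots\times U_t$ of pairwise disjoint sets of size $L$.
\end{lemma}

The second is the weak regularity lemma. In a $t$-uniform hypergraph, disjoint sets $V_1,\dots,V_t$ form a \emph{$\xi$-regular} tuple if passing to subsets $U_i\subseteq V_i$ with $|U_i|\geq\xi|V_i|$ never changes the density of transversal edges by more than $\xi$.

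\begin{lemma}[Chung, \cite{Chung}]\label{regularity}
For all $t$ and $\xi>0$ there is $m_1$ with the following property. Every $t$-uniform hypergraph on $n\geq m_1$ vertices has disjoint vertex sets $V_1,\dots,V_m$ of equal size, with $1/\xi\leq m\leq m_1$, which cover at least $(1-\xi)n$ vertices, and of which all but at most $\xi\binom mt$ of the $t$-tuples are $\xi$-regular.
\end{lemma}

The third is the bounded differences inequality~\cite{McD}. A function of $s$ independent variables, which changes by at most $c$ when one variable changes, is at distance at least $\lambda$ from its mean with probability at most $2\exp(-\lambda^2/(2c^2s))$. The same holds for a function of independent uniformly random permutations of total length $s$, which changes by at most $c$ under a transposition.

The fourth is the Local Lemma in the following form (see~\cite{MR}). Consider finitely many events determined by independent variables. Suppose that, for each event $A$, the probabilities of the events sharing a variable with $A$, including $A$, sum to at most $1/4$. Then with positive probability none of the events occurs.

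\subsection{Proof of Theorem~\ref{notlayeredcase}}

Call a family of edges of one colour \emph{$(\ell,\rho)$-linked} if the following holds for any two of its members $e$ and $e'$. When $\ell$ vertices of $V$ are chosen independently and uniformly, with probability at least $\rho$ the edges $e$ and $e'$ lie in the same component of the colouring induced on $e$, $e'$, and these vertices. Our first step is to show that the components given by Lemma~\ref{surplus} can be chosen consistently for almost all small sets.

\begin{lemma}\label{linked}
For every $\eta>0$ there are $\varepsilon,\rho\in(0,1)$ and integers $t$ and $\ell$ such that the following holds for large $n$. If the colouring is not $\eta$-layered, then there are $(\ell,\rho)$-linked families $\cR$ of red edges and $\cB$ of blue edges, with respect to which all but a proportion $\varepsilon/50$ of the $t$-subsets of $V$ have surplus at least $\varepsilon t$.
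\end{lemma}
\begin{proof}
Let $2\varepsilon$ be the constant given by Lemma~\ref{surplus} for $\eta/2$, let $s$ be sufficiently large in terms of $k$, $\eta$, and $\varepsilon$, and set
$$t=s-2k,\qquad\gamma=s^{-2k}/20,\qquad\ell=4s+3k,\qquad\rho=\gamma^9/4.$$
Let $\mu$ be the uniform probability measure on the edges. For an edge $e$, let $\Gamma(e)$ consist of the edges $f$ such that, with probability at least $\gamma$, the edges $e$ and $f$ lie in one component of the colouring induced on $e$, $f$, and $s$ independent uniform vertices. This relation is symmetric.

Call a pair $(g,e)$ with $e\in\Gamma(g)$ \emph{weak} if either $\mu(\Gamma(g))<\gamma$, or at least a third of the edges $f\in\Gamma(g)$ satisfy $\mu(\Gamma(e)\cap\Gamma(f))<\gamma^2$. The pairs of the first kind have measure at most $\gamma$. The triples $(g,e,f)$ with $g\in\Gamma(e)\cap\Gamma(f)$ and $\mu(\Gamma(e)\cap\Gamma(f))<\gamma^2$ have measure at most $\gamma^2$, so the other weak pairs have measure at most $3\gamma$. Let
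$$\cF(g)=\{e\in\Gamma(g):(g,e)\text{ is not weak}\}.$$

We claim that each $\cF(g)$ is $(\ell,\rho)$-linked. Given $e,e'\in\cF(g)$, there is a set of edges $f$ of measure at least $\gamma/3$ for which both $\Gamma(e)\cap\Gamma(f)$ and $\Gamma(e')\cap\Gamma(f)$ have measure at least $\gamma^2$. So, with probability at least $\gamma^5/4$, the first $3k$ random vertices form edges $g_1$, $f$, and $g_2$ such that consecutive terms of $e,g_1,f,g_2,e'$ are related by $\Gamma$. Four further groups of $s$ random vertices then supply the four connections with probability at least $\gamma^4$, which proves the claim.

Now let $S$ be a sample of $s$ independent uniform vertices of $V$. We first show that $S$ is unlikely to be visibly $(\eta/2)$-layered. Fix $j\geq1$, the colour which is to be called red, and the positions of $\sigma$ in the sample, and condition on the vertices of $\sigma$. These choices determine a partition $X,Y$ of $V$. By assumption, either $\big||X|-jn/k\big|>\eta n$ or more than $\eta n^k$ edges are wrong. By the bounded differences inequality, the sample inherits this failure, with $\eta/2$ in place of $\eta$, except with probability exponentially small in $s$. The same argument applies to $j=0$, and there are only $O(s^{k-1})$ choices in total. So, with probability at least $3/4$, the sample has $s$ distinct vertices and is not visibly $(\eta/2)$-layered.

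Next fix two disjoint sets of $k$ positions. The probability that they hold edges $g$ and $e$ in the same component of $S$ with $e\notin\Gamma(g)$ is at most $\gamma$. The probability that they hold a weak pair is at most $4\gamma$. So, with probability at least $3/4$, we have $e\in\cF(g)$ whenever $g$ and $e$ are disjoint edges in one component of $S$.

When both events occur, take $R$ and $B$ from Lemma~\ref{surplus}, choose $g_R\in R$ and $g_B\in B$, and delete $2k$ sample vertices which include $g_R\cup g_B$. The remaining $t$ vertices have surplus at least $2\varepsilon s-6k^2$ with respect to $(\cF(g_R),\cF(g_B))$. There are at most $s^{4k}$ choices for the positions of $g_R$, $g_B$, and the deleted vertices. By averaging, there are a fixed red edge $g_R$ and a fixed blue edge $g_B$ such that $t$ independent uniform vertices have this much surplus with probability at least $s^{-4k}/2$. Let $\cR=\cF(g_R)$ and $\cB=\cF(g_B)$.

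Changing one of the $t$ vertices changes the surplus by at most $4k$. As $s$ is large, the bounded differences inequality first shows that the mean surplus is at least $3\varepsilon s/2$, and then that the surplus is less than $\varepsilon t$ with probability at most $\varepsilon/100$. The lemma follows, since the $t$ vertices are distinct with probability tending to $1$.
\end{proof}

Fix the constants and families given by Lemma~\ref{linked}. Let $M$ be sufficiently large in terms of $k$, $\varepsilon$, $\rho$, and $\ell$, and let $n$ be sufficiently large in terms of $M$ and $t$.

A \emph{red box} consists of $k$ disjoint classes of size $M$, all of whose transversals are in $\cR$. A \emph{blue box} is defined in the same way using $\cB$. A \emph{mixed box} consists of disjoint classes $U_1,\dots,U_{k-1}$ of size $5M$ and $A,A'$ of size $2M$, such that all transversals of $(U_1,\dots,U_{k-1},A)$ are in $\cR$ and all transversals of $(U_1,\dots,U_{k-1},A')$ are in $\cB$. We call these two $k$-tuples its red and blue \emph{faces}. A red or blue box is its own only face.

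\begin{lemma}\label{boxes}
There is a collection of disjoint boxes such that, if $J$ of them are mixed and $Z_0$ is the set of vertices in no box, then $MJ/2-|Z_0|\geq\varepsilon n/3$.
\end{lemma}
\begin{proof}
Let $\zeta=\varepsilon/50$, and call a $t$-set \emph{good} if it has surplus at least $\varepsilon t$. Apply Lemma~\ref{regularity} to the hypergraph of good sets, with $\xi$ sufficiently small. At most $3\zeta\binom mt$ of the $t$-tuples have density less than $1/2$. By considering a random choice of $\lfloor m/t\rfloor$ disjoint tuples, we find at least $(1-4\zeta)\lfloor m/t\rfloor$ disjoint $\xi$-regular tuples of density at least $1/2$.

The \emph{pattern} of a sequence of $t$ vertices records which sets of $k$ positions hold edges of $\cR$, and which hold edges of $\cB$. Let $L$ be a constant which is large in terms of $M$, $t$, and $\varepsilon$. A \emph{block} consists of $t$ disjoint classes of size $L$ whose transversals are all good and all have the same pattern. As long as a proportion $\xi$ of each set in one of our regular tuples is unused, the pigeonhole principle and Lemma~\ref{erdos} give a block among its unused vertices. In this way we obtain disjoint blocks covering at least $(1-5\zeta)n$ vertices.

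In each block, take an optimal packing of a transversal. For every edge or junction of weight $z$, cut $\lfloor zL/M\rfloor$ boxes of the corresponding kind out of the corresponding classes. The boxes can be made disjoint because all loads are at most $1$. The rounding errors are bounded independently of $L$, so each block contributes at least $\varepsilon tL/2$ to $MJ/2-|Z_0|$. Hence $MJ/2-|Z_0|\geq(1-5\zeta)\varepsilon n/2-5\zeta n\geq\varepsilon n/3$.
\end{proof}

The mixed boxes will be turned into balanced complete $k$-partite hypergraphs, which we partition using the next lemma. A \emph{period} is a transversal of $k$ given classes, listed in a given order.

\begin{lemma}\label{partite}
There is $m_0=m_0(k)$ such that the following holds. Let $U_1,\dots,U_k$ be disjoint sets of equal size, and let $U_k$ be partitioned into $A$, $A'$, and $Z$ with $|A|,|A'|\geq|Z|+m_0$. Suppose that all transversals meeting $A$ are red, and all transversals meeting $A'$ are blue. Then $U_1\cup\dots\cup U_k$ can be partitioned into a red tight path ending in $A$ and a blue tight path ending in $A'$. Each path is a sequence of periods, and for each path we may prescribe any order of the classes in which $U_k$ comes last.
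\end{lemma}
\begin{proof}
Treat the vertices $z\in Z$ in turn. At least $m_0$ vertices of each class are always unused. So Lemma~\ref{erdos} gives two unused vertices in each of $U_1,\dots,U_{k-1}$ such that the $2^{k-1}$ transversals which they form with $z$ have the same colour. If it is red, use them to add two periods to the red path, the first ending with $z$ and the second with a new vertex of $A$. If it is blue, do the same with the blue path and $A'$. Afterwards, give each unused vertex of $A$ a period of the red path, and each unused vertex of $A'$ a period of the blue path. Any $k$ consecutive vertices form a transversal, and it has the required colour by construction.
\end{proof}

We are now ready to build the two cycles. A tight path or cycle \emph{visits} a face if it contains three consecutive periods of that face, all in the same order. Let $H=\binom{2k+\ell}{k}$.

\begin{claim}\label{connect}
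Let $C$ be a red tight cycle visiting the red face $F$ of a box, and let $F'$ be the red face of another box. Let $D\supseteq V(C)$ be a set of at most $\rho n/(4\ell)$ vertices which misses at least $M/2$ vertices in each class of $F$ and $F'$. Then we can insert at most $6kH$ vertices from outside $D$ into the visit to $F$, to obtain a red tight cycle visiting both $F$ and $F'$. The number of inserted vertices is divisible by $k$. The same holds for blue.
\end{claim}
\begin{proof}
Let $e$ and $e'$ be transversals of $F$ and $F'$ avoiding $D$. Since $\cR$ is linked, at least $\rho n^\ell/2$ sequences of $\ell$ distinct vertices outside $D\cup e\cup e'$ connect $e$ to $e'$ in red. Consider all the resulting sequences of $2k+\ell$ vertices, and keep those which induce the most common colouring on their positions. By Lemma~\ref{erdos}, there are disjoint classes $W_1,\dots,W_{2k+\ell}$ of size $6H$, avoiding $D$, all of whose transversals induce this colouring. The first $k$ lie in the classes of $F$, and the next $k$ in the classes of $F'$.

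In the colouring of the positions there is a sequence $e_0,\dots,e_h$ of adjacent red edges, with $h<H$, from the first $k$ positions to the next $k$. Order $e_0$ as in the visit to $F$. Order each $e_{i+1}$ by putting its new element in the place of the element leaving $e_i$. Replace each term of $e_0,\dots,e_{h-1},e_h,e_{h-1},\dots,e_0$ by three periods of the corresponding classes, always using new vertices. Two consecutive periods use the same classes except in at most one place. So any $k$ consecutive vertices correspond to some $e_i$, and form a red edge. Insert this path between two periods of the visit to $F$.
\end{proof}

Let $D$ always denote the set of vertices used so far, and call a box \emph{damaged} if it has more than $M/(4k)$ vertices in $D$. Go through the boxes which have a red face, skipping any box which is damaged when it is reached. Start the red cycle with three periods in the first box. Use Claim~\ref{connect} to extend it to each later box from the box visited most recently. Visits to different boxes are disjoint, so earlier visits are preserved. Then build a blue cycle in the same way. There are at most $n/M$ boxes, so throughout we have
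$$|D|\leq 12kHn/M.$$
The box visited most recently has at most $M/(4k)+6kH$ vertices in $D$. As $M$ is large, Claim~\ref{connect} therefore applies at every step.

Now fix $D$, and with it the set of damaged boxes. Every face of every undamaged box is visited by the cycle of its colour, and there are at most $4k|D|/M$ damaged boxes. Into the visit to each undamaged red or blue box, insert as many periods of unused vertices as possible. This misses at most $k|D|$ vertices of these boxes in total. Both cycles still have length divisible by $k$.

For Theorem~\ref{paths} only, we take one more step. Insert one further period into the red visit to some undamaged mixed box, and then delete the first $k-r$ of its $4k$ vertices, where $r$ is the remainder of $n$ on division by $k$. The red cycle becomes a red path, whose order is congruent to $n$ modulo $k$, and which still visits the same faces. The deleted vertices are no longer counted as part of the box.

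From each undamaged mixed box, remove fewer than $k$ unused vertices so that the number of its unused vertices is divisible by $k$. Each of these boxes has now lost at most $M/(2k)$ vertices. Let $J'$ be the number of them, and let $Z$ be the set of uncovered vertices outside them. By Lemma~\ref{boxes} and the choice of $M$,
$$(M/2-k)J'-|Z|\geq\varepsilon n/3-O(|D|+n/M)>0.$$
So we can distribute the vertices of $Z$ in groups of $k$ among these boxes, giving at most $M/2$ vertices to each, until fewer than $k$ are left. Counting modulo $k$, the number left is $r$ for Theorem~\ref{cycles}, and zero for Theorem~\ref{paths}.

Consider one of these boxes. Its unused vertices, together with the vertices it has received, number $kp$ for some integer $p$. We have $kp\leq(5k-1)M+M/2$, and so $p\leq 5M-M/(2k)$. Hence we can choose $p$ unused vertices from each of $U_1,\dots,U_{k-1}$. The other $p$ vertices form a $k$th class. It contains the unused parts of $A$ and $A'$, each of size at least $3M/2$, and at most $M$ further vertices. Thus Lemma~\ref{partite} applies.

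Cut the red visit to this box just after its second vertex in $A$. The $k$ vertices on either side of the cut form periods in a common order, which we prescribe for the red path in Lemma~\ref{partite}. Insert that path at the cut. Any $k$ consecutive vertices which straddle one of the two joins form a transversal of the red face, so the result is red. Do the same for blue, and repeat for every undamaged mixed box. This proves Theorem~\ref{notlayeredcase}. \qed

\subsection{Proof of Theorem~\ref{layeredcase}}

Let $\theta$ be sufficiently small in terms of $k$, and let $\eta=\theta^{k+1}$. Take $j$, $X$, and $Y$ as in Definition~\ref{layereddefinition}. We will label the vertices, arrange the labels into two words, and then replace the letters by vertices.

Call a set of $i\leq k$ vertices \emph{bad} if it lies in more than $\theta^{k+1-i}n^{k-i}$ wrong edges. The empty set is not bad, and an edge is bad exactly when it is wrong. If $|\tau|<k$ and $\tau$ is not bad, then double counting shows that $\tau+x$ is bad for at most $k\theta n$ vertices $x$. This has the following consequence.
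\begin{equation}\label{eq:clean}
\text{If $|D|\leq 2k$, then only $O(\theta n)$ vertices $x$ lie in a minimal bad subset of $D+x$.}
\end{equation}
A set is \emph{clean} if it has no bad subset. A vertex $v$ is \emph{exceptional} if $\{v\}$ is bad. There are at most $k\theta n$ exceptional vertices.

Label the non-exceptional vertices of $X$ by $\lx$, and those of $Y$ by $\ly$. An exceptional vertex $v$ is labelled $\ly$ if $\tau+v$ is red for at least a proportion $1/(40k)$ of the $(k-1)$-sets $\tau\not\ni v$ of type $j$. Failing that, it is labelled $\lx$ if $j\geq1$ and the same holds for type $j-1$. Otherwise it is labelled $\lz$. Let $c$ be the number of vertices labelled $\lz$.

A \emph{window} of a word is a set of $k$ consecutive positions. Call a word \emph{red} if each window has $j$ letters $\lx$ and $k-j$ letters $\ly$. Call it \emph{blue} if each window has either no $\lz$ and $j\pm1$ letters $\lx$, or exactly one $\lz$ and $j-1$ or $j$ letters $\lx$. Write $n=kq+r$ with $0\leq r<k$.

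\begin{claim}\label{words}
The $n$ labels can be arranged into a blue cyclic word of length $O(\theta n)$ and a red linear word. After discarding at most $r$ non-exceptional vertices, the same can be done with a red cyclic word. In both cases the length of the blue word is a multiple of $k$.
\end{claim}
\begin{proof}
If $j=0$, then no vertex is labelled $\lx$. Take the blue word $(\lz\ly^{k-1})^c$, and let the red word consist of the remaining letters.

Suppose that $j\geq1$. For letters $u$ and $v$, let $[uv]$ be the word $\lx^{j-1}uv\,\ly^{k-j-1}$. A cyclic word $u_1v_1\dots u_mv_m$ of even length \emph{expands} to $[u_1v_1]\dots[u_mv_m]$. Each window of the expansion consists of two consecutive letters of the original word, together with $j-1$ letters $\lx$ and $k-j-1$ letters $\ly$. So $(\lx\ly)^m$ expands to a red word. Also, a word expands to a blue word if it has no $\lx$ next to a $\ly$ and no $\lz$ next to a $\lz$.

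Set aside $r$ labels which spell the first $r$ letters of $[\lx\ly]$. Reserve a further $(j-1)q$ labels $\lx$ and $(k-j-1)q$ labels $\ly$ for the expansions. This leaves $a$ labels $\lx$, $b$ labels $\ly$, and $c$ labels $\lz$, where $a+b+c=2q$ and $a,b=q+O(\theta n)$.

If $c\leq1$, let $m=\min(a,b)$. The labels not used by $(\lx\ly)^m$ do not include both $\lx$ and $\ly$, and we arrange them in any cyclic order. If $c\geq2$, let $m=\min(a,b)-c$. Place the letters $\lz$ on a circle, put the $a-m$ spare letters $\lx$ in one gap, and spread the $b-m$ spare letters $\ly$ over the other gaps, leaving none empty. In both cases we get a word of even length $2q-2m=O(\theta n)$ which expands to a blue word.

The expansion of $(\lx\ly)^m$ is the red cyclic word. Reading it linearly and appending the $r$ labels which were set aside gives the red linear word.
\end{proof}

Take the red cyclic word for Theorem~\ref{cycles}, and the red linear word for Theorem~\ref{paths}. It remains to put each undiscarded vertex in a position carrying its label, so that every window becomes an edge with the colour of its word.

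\textbf{The blue word.} Place the vertices labelled $\lz$ arbitrarily. Fill each other position, independently and uniformly, with an undiscarded non-exceptional vertex having the right label. There are at least $n/(2k)$ choices for each. A window without $\lz$ becomes a red edge with probability $O(\eta)$. By the definition of the labels, a window with $\lz$ becomes a red edge with probability at most $1/(20k)$. Two given positions receive the same vertex with probability $O(1/n)$.

Each of these events shares a position with at most $2k$ windows and with $O(\theta n)$ pairs of positions. The corresponding probabilities sum to at most $1/10+O(\theta)\leq1/4$. So the Local Lemma gives the required blue cycle. The labels of the remaining vertices are exactly the letters of the red word.

\textbf{Exceptional vertices in the red word.} Put the remaining exceptional vertices in positions carrying their labels, at distance at least $4k$ from each other and from any end of the word. For each such vertex $v$ in turn, we fill the $k-1$ positions on either side of it. These form $k-1$ pairs at distance $k$, and the two positions in a pair carry the same letter. Each window containing $v$ uses one position from every pair.

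Fill these positions independently and uniformly from $X$ or $Y$, according to their letters. By the definition of the label of $v$, a given choice of one position from each pair forms a red edge with $v$ with probability at least $1/(50k)$. Applying the Cauchy--Schwarz inequality once for each pair, all $2^{k-1}$ choices do so with probability at least $(50k)^{-2^{k-1}}$. On the other hand, (\ref{eq:clean}) shows that with probability $1-O(\theta)$ the $2k-2$ vertices are distinct, still available, and form a clean set. So we can satisfy all these requirements at once. Call the positions filled so far \emph{fixed}, and the others \emph{free}. Every window containing an exceptional vertex is now fixed and red.

\textbf{The rest of the red word.} We fill the free positions at random, and then correct the result by exchanges in the manner of Sauer and Spencer~\cite{SS}. A \emph{conflict} is a minimal bad set of at least two vertices lying in a window. If there are no conflicts, then every window without an exceptional vertex is a clean edge of type $j$, and so is red. Every conflict uses a free position, because the non-exceptional fixed vertices in any window form a clean set.

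The \emph{neighbours} of a position $p$ are the vertices in the other positions at distance less than $k$ from $p$. Say that $p$ is \emph{unsafe} for a non-exceptional vertex $v$ if $v$ forms a minimal bad set with some of the neighbours of $p$.

Fill the free positions by a uniformly random bijection which respects the labels. Reveal the vertices of a window one at a time and apply (\ref{eq:clean}). This shows that the window contains a conflict with probability $O(\theta)$. In the same way, a position with no fixed neighbours is unsafe for a given non-exceptional $v$ with probability $O(\theta)$, and only $O(\theta n)$ positions have fixed neighbours. A transposition changes the number of positions which are unsafe for $v$ by at most $4k$. By Markov's inequality and the bounded differences inequality, there is a filling with $O(\theta n)$ conflicts in which every non-exceptional vertex has $O(\theta n)$ unsafe positions.

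While there is a conflict, take a vertex $v$ of it in a free position $p$. We look for a vertex $v'$ with the same label, in a free position $p'$ at distance at least $k$ from $p$, such that $p'$ is safe for $v$ and $p$ is safe for $v'$. Exchanging $v$ and $v'$ then destroys a conflict and creates none. In particular, at most $O(\theta n)$ exchanges are ever made, so at all times only $O(\theta n)$ positions are unsafe for $v$. By (\ref{eq:clean}), the position $p$ is unsafe for only $O(\theta n)$ vertices. At least $n/(2k)$ free positions carry the label of $v$, so a suitable $v'$ always exists. The process ends with no conflicts, which proves Theorem~\ref{layeredcase}. \qed

\section{Discussion}

For each $k\geq4$, Theorem~\ref{paths} leaves Question~\ref{question} open for finitely many $n$. Our bound on these is very large, because of Lemmas~\ref{erdos} and~\ref{regularity}. The proofs for $k=2$ and $k=3$ in~\cite{GG,Stein} work for all $n$, and it would be interesting to find such an argument in general.

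When $k$ does not divide $n$, the number of vertices which must be left uncovered in Theorem~\ref{cycles} is not determined by our proof. For large $n$, let $c_k$ denote this number in the worst case. Theorem~\ref{cycles} and the construction in~\cite{LP} give $1\leq c_k\leq k-1$.

\begin{question}
Is $c_k=k-1$ for every $k\geq3$?
\end{question}

One may also allow the two cycles to have the same colour. For $k=3$ and large $n$, a partition then always exists, by the work of Garbe, Mycroft, Lang, Lo, and Sanhueza-Matamala reported in~\cite{LP}. For larger $k$, Theorem~\ref{cycles} gives such a partition when $n$ is a large multiple of $k$. The other residues need a further idea, since all the cycles built in Section~3.1 have length divisible by $k$.

Finally, Lemma~\ref{tree} depends on there being only two colours. With three colours the components need not form a tree, and it is not clear what should replace the direction of a hole.

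\end{document}
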